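# The Goldman bracket makes Hitchin components toric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldman proved that a simple closed curve commutes under his bracket only with the curves from which it can be separated, and Chas and Gadgil showed that brackets of high powers count the intersections of arbitrary curves. We show that sums of curves behave very differently. The Goldman Lie algebra of a closed surface of genus at least two contains an explicit abelian subalgebra that commutes with no essential simple curve. For every $n$, its traces form a completely integrable system with compact fibers on the Hitchin component of $GL_n(\mathbb R)$.

We solve this system. Hitchin representations correspond bijectively to certain maximal real algebraic curves, each with a line bundle. The areas of the ovals generate a Hamiltonian torus action, which identifies the Hitchin component with $\mathbb C^p$ and its standard action.

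## 1. Introduction

Goldman [Go1] found his Lie bracket of curves by computing the Poisson brackets of trace functions on spaces of representations of a surface group. Disjoint curves commute, and he proved the converse when one of the curves is simple. Chas and Gadgil [CG] proved that brackets of suitable high powers count the intersections of arbitrary curves, on orbifolds as well as surfaces. Wakuda [W] gave further criteria for disjointness.

Commuting curves matter because they give commuting flows. A pants decomposition gives the Fenchel–Nielsen twists on Teichmüller space. Hitchin [H2] discovered the higher rank analogues of Teichmüller space, and parametrized them by solving a partial differential equation. Sun, Wienhard and Zhang [SWZ, SZ] completed the twists to a half-dimensional family of commuting flows on these components. Their system depends on a pants decomposition, and its fibers are not compact. Camacho-Cadena [Ca] found periodic flows of non-simple curves, for $PSL_3(\mathbb R)$ and a pair of pants.

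Here we construct and solve a polynomial integrable system with compact fibers, for every closed hyperbolic surface and every rank. It gives an algebraic parametrization of the Hitchin component.

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ and put $N=2g+1$. We realize $\pi=\pi_1(\Sigma)$ as the kernel of the homomorphism
$$T=\langle a,c\mid a^N=c^N=(a^{-1}c)^N=1\rangle\longrightarrow \mathbb Z/N,\qquad a\mapsto1,\quad c\mapsto-1 .$$
Given a representation $\rho$ of $\pi$ of rank $n$, let $A$ and $C$ be the images of $a$ and $c$ in the induced representation of $T$, and set
$$P_\rho(X,Y,Z)=\det(Z+XA+YC).$$
This polynomial defines a compact curve $\Gamma_\rho$, of arithmetic genus
$$p=n^2(g-1)+1,$$
in a complex symplectic surface $(U,\Omega)$ that depends only on $g$. The cokernel of the matrix defines a sheaf $\mathcal L_\rho$ on $\Gamma_\rho$.

Since $N$ is odd, the Fuchsian representation of $T$ has a unique lift $j:T\to SL_2(\mathbb R)$. Let $\mathrm{Hit}_n$ be the component of $\mathrm{Hom}(\pi,GL_n(\mathbb R))/GL_n(\mathbb R)$ that contains $\mathrm{Sym}^{n-1}j|_\pi$. It is the product of Hitchin's component for $PSL_n(\mathbb R)$ with $H^1(\Sigma;\mathbb R)$, and has dimension $2p$.

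In Section 4 we define *Harnack curves* in $U$. They have $p+1$ real components, the largest possible number. Of these, $p$ bound discs called *holes*, which may shrink to points. A real line bundle is *odd* if its Euler characteristic is zero and it is a Möbius band over every oval. Our two main results hold for all $g\geq 2$ and $n\ge1$.

**Spectral Curve Theorem.** *The map $\rho\mapsto(\Gamma_\rho,\mathcal L_\rho)$ identifies $\mathrm{Hit}_n$ with the set of pairs consisting of a Harnack curve of arithmetic genus $p$ and an odd line bundle on its normalization. The areas of the holes map the space of these curves homeomorphically onto $[0,\infty)^p$.*

**Torus Action Theorem.** *The coefficients of $P_\rho$ commute under the Goldman bracket. There is a symplectomorphism from $\mathrm{Hit}_n$ to $\mathbb C^p$ under which the areas of the holes become the standard moment map of the torus $(S^1)^p$.*

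The theorems concern $GL_n$. We do not claim that the torus preserves the two factors of $\mathrm{Hit}_n$, or that the construction is equivariant under the mapping class group.

The model for these statements is the theorem of Kenyon and Okounkov [KO]. It identifies positive dimer weights with Mikhalkin's simple Harnack curves [M1] together with a divisor, and it uses areas of holes as coordinates. The case $n=1$ belongs to that theory, as extended in [GKe, BCT].

Our matrix is a Kasteleyn operator with matrix weights. The commutation of its spectral invariants is essentially an instance of the non-commutative dimer system of Goncharov and Kontsevich [GKo]. We prove it directly because we need the speed of the flows. What is new is the real and global description for $n\ge2$. The positivity used for dimers is not available here: the plane curves have $n$-fold points on the coordinate lines, and they are not simple Harnack curves.

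The main lemma says that a limit of Harnack curves is a Harnack curve. An intersection number, in the tradition of complex orientation formulas and of the quantum index [R, M2], shows that the limit is reduced. A positive residue then shows that ovals cannot collide. Harnack curves with odd bundles therefore fill whole components of the character variety, and Hitchin's count of components tells us which one.

Section 2 constructs the curve and the sheaf, and Section 3 computes the Goldman bracket. Section 4 defines Harnack curves, and Section 5 gives examples in every genus and rank. Section 6 bounds the areas from below. Section 7 contains the main lemma, and Section 8 the proofs of the theorems.

## 2. The spectral curve and the spectral sheaf

### 2.1. The surface $U$

The group $\mu$ of $N$-th roots of unity acts on $\mathbb P^2$ by $(X,Y,Z)\mapsto(\zeta X,\zeta^{-1}Y,Z)$. Put $F=X^N+Y^N+Z^N$, and call the $3N$ points $F=XYZ=0$ the *base points*. Let $\Lambda_n$ be the affine space of $\mu$-invariant forms of degree $nN$ that are congruent to $F^n$ modulo $XYZ$ and vanish to order at least $n$ at the base points.

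A representation of $\pi$ of rank $n$ is the same as a representation of $T$ on a graded space $V=\bigoplus_{i\in\mathbb Z/N}V_i$, with $\dim V_i=n$, in which $A$ and $C$ have degrees $1$ and $-1$. Each of $A$, $C$ and $A^{-1}C$ is diagonalizable, and has every $N$-th root of unity as an eigenvalue of multiplicity $n$. Hence $P_\rho\in\Lambda_n$.

Let $\hat S$ be the blow-up of the base points, and $D\subset\hat S$ the proper transform of $XYZ=0$. The group $\mu$ acts freely off $D$. Set
$$S=\hat S/\mu,\qquad U=(\hat S\setminus D)/\mu,$$
$$u=\frac{XY}{Z^2},\qquad v=\frac{X^N}{Z^N},\qquad w=\frac{Y^N}{Z^N},\qquad \Omega=\frac{du}u\wedge\frac{dv}v .$$
The surface $U$ is the union of the torus with coordinates $(u,v)$ and three exceptional affine lines. On $\hat S$ the divisor of $\Omega$ is $-D$, so $\Omega$ is symplectic on $U$.

For $P\in\Lambda_n$, let $\hat\Gamma_P$ be the pullback of $\operatorname{div}P$ minus $n$ times the exceptional curves. It misses $D$, because $P\equiv F^n$. Let $\Gamma_P\subset U$ be its quotient. We often identify $P$ with $\Gamma_P$.

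**Lemma 2.1.**

1. *Every compact curve in $U$ belongs to some $\Lambda_k$. Curves in $\Lambda_k$ and $\Lambda_l$ have intersection number $kl(2g-2)$. Those in $\Lambda_k$ have arithmetic genus $k^2(g-1)+1$.*
2. *If $\Gamma=\Gamma_P$ is reduced, then $P'\mapsto\operatorname{Res}(P'\Omega/P)$ identifies the tangent space of $\Lambda_n$ with $H^0(\Gamma,\omega_\Gamma)$.*

*Proof.* A compact curve in $U$ comes from an invariant plane curve that meets the coordinate lines only at base points. Its multiplicity at a base point equals its intersection number there with the line. Since $\mu$ is transitive on the base points of each line, the degree is $kN$ and all these multiplicities equal $k$. The coefficient of $Z^{kN}$ in its equation is not zero. When this coefficient is normalized to $1$, the equation lies in $\Lambda_k$. The numerical statements follow from $\Gamma_F^2=(N^2-3N)/N$ and adjunction.

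The forms $P'\Omega/P$ are the invariant sections of $K_{\hat S}+\hat\Gamma$. Since $\hat S$ is rational, the residue map from $H^0(K_{\hat S}+\hat\Gamma)$ to $H^0(\omega_{\hat\Gamma})$ is an isomorphism. Taking invariants gives (2). ∎

As $N$ is odd, the real points of $U$ are those of $\hat S\setminus D$. The coordinate lines cut $\mathbb{RP}^2$ into four triangles. The positive triangle is a component $R_0$ of $\mathbb RU$. The real exceptional lines join the other three cyclically into an annulus $R_1$. We orient $\mathbb RU$ by $\Omega$.

A curve in $\Lambda_k$ meets each exceptional line $k$ times. So the real locus of a real curve in $\Lambda_k$ has class $k$ in $H_1(\mathbb RU;\mathbb Z/2)=\mathbb Z/2$.

### 2.2. Recovering the representation

Let $\mathcal E_\rho$ be the cokernel on $\mathbb P^2$ of
$$K=Z+XA+YC:\ V\otimes\mathcal O(-2)\longrightarrow V\otimes\mathcal O(-1).$$
It is $\mu$-equivariant, and its cohomology vanishes.

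Near a base point choose coordinates $(x,y)$ in which the coordinate line is $y=0$. Eliminating an invertible block presents $\mathcal E_\rho$ by an $n\times n$ matrix $xI+yM(x,y)$. On the blow-up put $x=y\xi$, and take the cokernel of $\xi I+M$. Both cokernels are free over the functions of $y$ on the same $n$ generators. Therefore the first is the direct image of the second.

This defines an equivariant sheaf on $\hat\Gamma_\rho$, which descends to a sheaf $\mathcal L_\rho$ on $\Gamma_\rho$. It is determined by $\mathcal E_\rho$, since $\xi$ acts as $x/y$. Locally on $U$ it is the cokernel of a square matrix that depends analytically on $\rho$ and whose determinant defines $\Gamma_\rho$.

The direct image of $\mathcal O_{\hat S\setminus D}$ on $U$ is $\bigoplus_{i\in\mathbb Z/N}\tau^i$, where $\tau$ is a real line bundle with $\tau^N\cong\mathcal O$.

**Proposition 2.2.** *Let $\Gamma\in\Lambda_n$ be integral. Then $\rho\mapsto\mathcal L_\rho$ is a bijection from the conjugacy classes of representations with $\Gamma_\rho=\Gamma$ to the classes of torsion-free sheaves $\mathcal L$ of rank one with*
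$$H^0(\Gamma,\mathcal L\otimes\tau^i)=H^1(\Gamma,\mathcal L\otimes\tau^i)=0\quad\text{for all }i.\tag{1}$$
*This holds over $\mathbb R$ and over $\mathbb C$, and both directions work in families. These representations are absolutely irreducible. Conjugation by $a\in T$ preserves $\Gamma_\rho$ and tensors $\mathcal L_\rho$ with $\tau^{\pm1}$.*

*Proof.* The local presentations show that $\mathcal L_\rho$ is torsion-free of rank one. Condition (1) is the vanishing of $H^*(\mathcal E_\rho)$.

Conversely, pull $\mathcal L$ back to $\hat\Gamma$ and push it to $\mathbb P^2$. We get a pure one-dimensional sheaf $\mathcal E$ of degree $nN$ without cohomology. Such a sheaf has a minimal resolution
$$0\to V'\otimes\mathcal O(-2)\to V\otimes\mathcal O(-1)\to\mathcal E\to0,\qquad V=H^0(\mathcal E(1)),$$
with $\dim V=\dim V'=nN$; see [B]. The resolution is canonical, hence equivariant. It exists in families by cohomology and base change.

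Since $(0:0:1)$ is not in the support, the coefficient of $Z$ identifies $V'$ with $V$. The matrix becomes $Z+XA+YC$, with $A$ and $C$ of degrees $1$ and $-1$.

At a base point, $x=y\xi$ annihilates $\mathcal E/y\mathcal E$. Thus the cokernel of $Z+XA$ on the line $Y=0$ is a sum of reduced skyscraper sheaves at base points. This says that $A^N=1$. The other two lines give $C^N=(A^{-1}C)^N=1$. We have constructed the inverse map.

A subrepresentation would factor $P_\rho$. Conjugation by $a$ shifts the grading, which changes the equivariant structure by a character. ∎

## 3. The Goldman bracket of the coefficients

The quotient of $\Sigma$ by $T/\pi$ is a sphere with three cone points. A theta graph separating them lifts to a trivalent graph in $\Sigma$. The holonomies along the lifts of its three edges are the blocks of $1$, $A$ and $C$.

For an invariant function $f$, write $df=\operatorname{tr}(f_A\,dA+f_C\,dC)$. Then $df$ is a twisted cycle on the graph. Its coefficient on the $A$-edges is $f_AA$ at the initial vertex and $Af_A$ at the terminal vertex, and similarly for $C$.

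Goldman's Poisson bracket is the intersection pairing of these cycles, taken with the trace form [Go1]. To compute it, push the second cycle to the left of every edge, then to the right, and average. A vertex contributes $\frac12\operatorname{tr}(\phi_1\phi_2'-\phi_2\phi_1')$, where $\phi_i,\phi_i'$ are the outgoing coefficients on two consecutive edges. The two vertices of the theta graph have opposite cyclic orders. So, up to a universal sign, the Hamiltonian vector field of $f$ is
$$\dot A=\tfrac12(Cf_CA-Af_CC),\qquad \dot C=\tfrac12(Cf_AA-Af_AC).\tag{2}$$

**Proposition 3.1.** *Let $f$ be a function of $P_\rho$. Its Hamiltonian flow preserves $P_\rho$. If $\Gamma=\Gamma_\rho$ is smooth, the flow translates $\mathcal L_\rho$ along*
$$\operatorname{Jac}\Gamma=H^0(\omega_\Gamma)^*/H_1(\Gamma;\mathbb Z)$$
*with velocity $\pm df$, under the identification of Lemma 2.1. The sign is universal.*

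*Proof.* It suffices to take $f=\log P_\rho(q)$ for a general point $q=(X_0,Y_0,Z_0)$, since these differentials span the cotangent space of $\Lambda_n$. Put $K_0=K(q)$. Then $f_A$ and $f_C$ are the components of degrees $-1$ and $1$ of $X_0K_0^{-1}$ and $Y_0K_0^{-1}$. Taking these components amounts to averaging over the $\mu$-orbit of $q$. We compute first and average afterwards.

Put $\alpha=X_0K_0^{-1}A$, $\gamma=Y_0K_0^{-1}C$ and $(s,t,r)=(X/X_0,Y/Y_0,Z/Z_0)$. Keeping $K_0$ fixed, we have
$$R:=K_0^{-1}K=r+(s-r)\alpha+(t-r)\gamma,$$
and (2) gives $\dot R=\frac12(s+t)[\gamma,\alpha]$. Hence
$$\dot R=[R,M_1]=[R,M_2],\qquad M_1=\frac{(s+t)\,\alpha}{2(t-r)},\qquad M_2=-\frac{(s+t)\,\gamma}{2(s-r)} .$$
In particular $\det R$ does not change.

The deformation of the cokernel is trivial on each of the sets $t\ne r$ and $s\ne r$, which cover $\mathbb P^2\setminus\{q\}$. On their intersection, $M_1-M_2$ acts on the cokernel as the scalar
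$$h=-\frac{r(s+t)}{2(s-r)(t-r)} .$$
So the velocity of the sheaf is the Čech class $\pm h\in H^1(\hat\Gamma,\mathcal O)$.

The Serre pairing of $h$ with $\operatorname{Res}(P'\Omega/P)$ is the sum of the iterated residues of $hP'\Omega/P$ at $\hat\Gamma\cap\{s=r\}$. By the residue theorem on the line $s=r$, this sum is, up to sign, the iterated residue at $q$. In the chart $r=1$ we have $\Omega=\pm N\,ds\wedge dt/(st)$. The pairing is therefore $\pm NP'(q)/P(q)$.

Averaging does not change this number, and descending to $\Gamma$ divides it by $N$. The result is $\pm df(P')$. ∎

For $i\equiv k\pmod N$, define an element of the Goldman Lie algebra of $\Sigma$ by
$$z_{ik}=\sum_x\ \sum_{m\in\mathbb Z/N}\langle a^mxa^{-m}\rangle .$$
Here $x$ runs over the words with $i$ letters $a$ and $k$ letters $c$, and $\langle\,\cdot\,\rangle$ denotes a conjugacy class in $\pi$.

**Corollary 3.2.** *The elements $z_{ik}$ commute with each other.*

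*Proof.* For $i+k>0$, the trace of $\rho(z_{ik})$ is a fixed nonzero multiple of the coefficient of $X^iY^k$ in $\log P_\rho(X,Y,1)$. So the bracket of two such elements has trace zero in every representation. Surface groups are conjugacy separable [St], and characters of a finite group span its class functions. Hence the bracket is zero. ∎

## 4. Harnack curves and odd bundles

A smooth connected real curve of genus $p$ has at most $p+1$ real components, called *ovals*. When equality holds, the ovals divide it into two halves. Each half induces a *complex orientation* on them.

A *solitary node* is a point with real local equation $x^2+y^2=0$. To *open* it is to replace that equation locally by $x^2+y^2=\varepsilon$, with $\varepsilon>0$ small.

**Definition 4.1.** A smooth real curve $\Gamma\in\Lambda_n$ with $p+1$ ovals is a *Harnack curve* if there are a half $\Gamma^+$ and a closed subsurface $W\subset\mathbb RU$ such that:

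1. $\partial\Gamma^+=\partial W$ as oriented curves.
2. The components of $W$ are $p$ discs, the *holes*, and one non-compact piece. The boundary of that piece is the *rim*.
3. If the rim is contractible, it encloses a hole.

An integral real curve whose only singularities are solitary nodes is a *Harnack curve* if it has these topological properties once its nodes are opened. We write $\mathcal B$ for the set of Harnack curves in $\Lambda_n$.

By (3), a node is always a hole of area zero. By the end of §2.1, the rim is contractible exactly when $n$ is even.

Let $O_i$ be the boundary of the $i$-th hole and $J_i$ its $\Omega$-area. If the hole is a node, $O_i$ denotes a small loop around it on one branch.

**Lemma 4.2.** *The areas extend to analytic local coordinates on $\Lambda_n(\mathbb R)$ near each point of $\mathcal B$, with $dJ_i=\pm\oint_{O_i}$. In these coordinates $\mathcal B$ is given by $J_i\ge0$ for all $i$. In particular, smooth curves are dense in $\mathcal B$.*

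*Proof.* Near a node, the Morse lemma gives the nearby curves the equation $x^2+y^2=t_i$. Then $J_i$ is $t_i$ times a positive analytic function. A nearby curve is Harnack exactly when all $t_i\ge0$. The formula for $dJ_i$ is the first variation of area.

Suppose that a section of $\omega_\Gamma$ has zero period on every $O_i$. It has no residues, so it is holomorphic on the normalization. If the normalization has genus $\gamma$, the section has zero periods on $\gamma$ disjoint and homologically independent ovals. Hence it vanishes. By Lemma 2.1, the $dJ_i$ form a basis. ∎

Let $\nu:\tilde\Gamma\to\Gamma$ be the normalization of a Harnack curve. It has genus $\gamma$ and $\gamma+1$ ovals. Its odd bundles are the real line bundles of degree $\gamma-1$ that have odd degree on every oval. An example is $\mathcal O(q_1+\dots+q_\gamma-q_0)$, with one point on each oval.

The components of the real Picard group are distinguished by the degree and these parities [GH]. So the odd bundles form a connected real torus of dimension $\gamma$.

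We call their direct images under $\nu$ *odd sheaves*. Equivalently, a real torsion-free sheaf of rank one and Euler characteristic zero is odd if it is not locally free at any node and is a Möbius band over each oval.

Let $\mathcal H\subset\mathrm{Hom}(\pi,GL_n(\mathbb R))$ be the set of $\rho$ for which $\Gamma_\rho$ is Harnack and $\mathcal L_\rho$ is odd. Put $\mathcal M=\mathcal H/GL_n(\mathbb R)$.

**Lemma 4.3.**

1. *Every odd sheaf is $\mathcal L_\rho$ for a unique $[\rho]\in\mathcal M$.*
2. *A torsion-free limit of odd sheaves is odd, provided the limit curve is Harnack.*
3. *The map $\mathcal M\to\mathcal B$ is proper and surjective, and its fibers are connected tori.*
4. *The set $\mathcal H$ is open.*

*Proof.* (1) A nonzero real section of an odd bundle would have at least $\gamma+1$ zeros, whereas the degree is $\gamma-1$. So the bundle has no cohomology. Tensoring with $\tau$ preserves oddness, because $N$ is odd. Now apply Proposition 2.2.

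(2) Oddness along an oval passes to the limit. Suppose the limit sheaf were locally free at a node. Then the nearby sheaves would be trivial line bundles near that point. But each of them has there either a node at which it is not locally free, or an oval over which it is a Möbius band.

(3) The compactified Jacobian of a family of integral curves is proper [AK]. Our curves have smooth real points, so its real points are represented by real sheaves. Hence, over a convergent sequence in $\mathcal B$, any sequence of odd sheaves has a convergent subsequence. The limit is odd by (2). The corresponding classes of representations converge by (1) and Proposition 2.2.

(4) Only the nodes need attention. At a node, $\mathcal L_\rho$ is presented by a real $2\times2$ matrix that vanishes there. Its determinant has a definite Hessian, which we may take to be positive. Write the matrix as the map $e\mapsto\alpha e+\beta\bar e$ on $\mathbb R^2=\mathbb C$, with determinant $|\alpha|^2-|\beta|^2$. After linear changes of frames and coordinates, $\alpha=x+iy$ and $\beta=0$ to first order.

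For a nearby representation we may therefore use $\alpha$ as a coordinate, and assume that $\beta$ is $\frac13$-Lipschitz in $\alpha$. If $\beta(0)=0$, the curve has a solitary node at which the sheaf is not locally free.

If $\beta(0)\ne0$, the determinant is negative at $\alpha=0$, so there is a small oval around that point. On this oval $|\beta-\beta(0)|\le|\beta|/3$. Thus $\beta$ has winding number zero, while $\alpha$ has winding number one. The kernel is given by $e/\bar e=-\beta/\alpha$, so it is a Möbius band, and so is the cokernel.

By Lemma 4.2 the nearby curve is Harnack, and we have just seen that its sheaf is odd. ∎

## 5. Examples

**Proposition 5.1.** *For every $g\ge2$ and $n\ge1$, the space $\Lambda_n$ contains a smooth Harnack curve.*

*Proof.* We double a simple Harnack curve along short slits.

Put $y=(1+v+w)/u$. Since $vw=u^N$,
$$(v-w)^2=(uy-1)^2-4u^N,\qquad \Omega=\frac{du\wedge dy}{v-w}.\tag{3}$$
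The map $(u,y)$ extends to a double cover from $U$ to the total space $L$ of $\mathcal O_{\mathbb P^1}(g-1)$, whose fiber coordinate at $u=\infty$ is $y/u^{g-1}$. The cover is branched along $(uy-1)^2=4u^N$ and along $u=\infty$. Its deck involution $\iota$ exchanges $X$ and $Y$, and reverses $\Omega$.

Choose a smooth simple Harnack curve
$$\Theta:\quad \eta^n+\theta_1(u)\eta^{n-1}+\dots+\theta_n(u)=0,\qquad\deg\theta_k=k(g-1),$$
transverse to the lines $\eta=0$, $u=0$ and $u=\infty$ in $L$. Such curves exist, and have the following properties [M1, MR].

- The genus of $\Theta$ is $e=\frac12(n-1)(n(g-1)-2)$, and it has $e+1$ ovals.
- One oval contains all the $m=n(g+1)$ points of $\Theta$ on the three lines. The points on any one line have the same sign. We normalize so that $u>0$ at those on $\eta=0$, and $\eta>0$ at those on $u=0$.
- The map $(\log|u|,\log|\eta|)$ sends a half $\Theta^+$ diffeomorphically onto the interior of the image of $\Theta$. That image has $e$ bounded and $m$ unbounded convex complementary regions. Each lifts to a region in one real quadrant, bounded there by an oval or an arc of $\Theta$.

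Thus, for the right choice of half, $\partial\Theta^+$ is the boundary of these $e+m$ regions, oriented by $d\log u\wedge d\log\eta$.

Substitute $y=t\eta$, with $t>0$ large, and let $\Gamma_t$ be the preimage of $\Theta$ in $U$. Its equation is
$$\sum_{k=0}^n t^k\,\theta_k(u)\,u^k(1+v+w)^{n-k}=0,\qquad\theta_0=1 .$$
In homogeneous form the $k$-th term is divisible by $(XYZ)^kF^{n-k}$. So $\Gamma_t\in\Lambda_n$.

*The ovals.* By (3), $\mathbb RU$ is a double cover, folded along the boundary, of the complement in $\mathbb RL$ of
$$G_t=\{u>0,\ |tu\eta-1|<2u^{N/2}\}.$$
On compact sets, $G_t$ is a thin strip that converges to the union of three cuts:
$$\{\eta=0,\ u\ge0\},\qquad\{u=0,\ \eta\ge0\},\qquad\{u=\infty\}.$$

Near each of its $m$ points on the cuts, $\mathbb R\Theta$ crosses $G_t$ in a short interval. The ends of these intervals are $2m$ distinct branch points. The intersection number of $\Theta$ with the branch divisor is $(2p-2)-2(2e-2)=2m$. Hence all branch points are simple, and $\Gamma_t$ is smooth.

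There are two ovals of $\Gamma_t$ over each of the $e$ small ovals of $\Theta$, and one over each of the $m$ arcs. The total is $2e+m=p+1$.

*The surface $W$.* The closures of the $m$ unbounded regions meet the three lines only along the cuts. Add or remove a thin strip, so that each region ends on $\partial G_t$ instead. Let $W$ be the preimage of the resulting $e+m$ disjoint regions.

Each bounded region gives two discs. Each of the others, except the one that reaches $\eta=\infty$, has become a compact disc meeting the branch locus in one arc. It therefore gives one disc. The last region gives the non-compact piece. This proves (2) of Definition 4.1.

The quadrants of the regions alternate along $u=0$, starting with the positive quadrant at the corner $u=\eta=0$. If $n$ is even, the corner region and the last region both lie in the positive quadrant, above $G_t$. There $v$ and $w$ are positive. So $R_0$ contains both the rim and a hole, which proves (3) of the definition.

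*The orientation.* Away from the three lines, $v-w\sim\pm uy$. So $\Omega\sim\pm\,d\log u\wedge d\log\eta$ on the two sheets. The lift of $\Theta^+$ to the positive sheet is connected and has no real points, and hence lies in one half $\Gamma_t^+$. Thus $\partial\Gamma_t^+$ and $\partial W$ have the same orientation on the positive sheet.

The involution $\iota$ preserves $W$ and reverses its orientation. It exchanges the halves of $\Gamma_t$, since it has real fixed points on $\Gamma_t$. So the two orientations also agree on the other sheet. ∎

**Remark 5.2.** For the Fuchsian representation $\rho=j|_\pi$, the polynomial $P_\rho$ is the product of the $\mu$-translates of
$$X^2+Y^2+Z^2-2\cos(\pi/N)\,(XY+YZ+ZX).$$
So $\Gamma_\rho$ is rational. The Main Theorem will show that its $4g-3$ holes are all nodes, and that $\rho$ is the fixed point of the torus action on $\mathrm{Hit}_2$.

## 6. Quantitative growth of the holes

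Put $\operatorname{Log}=(\log|u|,\log|v|)$. On each real quadrant this map preserves area. For $b\in\mathbb R^2$, let $T_b\subset U$ be the compact torus $\operatorname{Log}^{-1}(b)$.

**Lemma 6.1.** *If $P\in\mathcal B$, then*
$$J_1+\dots+J_p\ \ge\ \operatorname{area}\{b:\ |P|>|F|^n\text{ on }T_b\}.$$
*Consequently $J_1+\dots+J_p\to\infty$ as $P\to\infty$ in $\Lambda_n$.*

*Proof.* By Lemma 4.2 we may assume that $\Gamma=\Gamma_P$ is smooth. Suppose that $|P|>|F|^n$ on $T_b$. We show that $T_b$ meets a hole, which gives the inequality.

Use rational coefficients. The torus $T_b$ is null-homologous in $S$, because it misses the components of $D$ and the exceptional curves, which generate $H_2(S)$. So in $S\setminus\Gamma$ it is homologous to the tube around a class $\sigma\in H_1(\Gamma)$. Conjugation preserves the orientation of $T_b$ and reverses the circles of a tube. Hence we may take $\sigma$ anti-invariant under conjugation.

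The intersection number of $T_b$ with the $i$-th hole is $\pm\sigma\cdot O_i$. Suppose that $T_b$ misses every hole. The $O_i$ span the invariant part of $H_1(\Gamma)$, which pairs perfectly with the anti-invariant part. Thus $\sigma=0$.

The form $(P-F^n)\Omega/P$ is holomorphic on $S\setminus\Gamma$. It follows that
$$\int_{T_b}\Bigl(1-\frac{F^n}P\Bigr)\,\Omega=0 .$$
This is impossible, since $\Omega$ is a real area form on $T_b$ and $1-F^n/P$ has positive real part there.

For the last statement, write $P=F^n+tP'$ with $t\to\infty$. Along a subsequence we may assume $P'\to P'_\infty\ne0$. The set of $b$ for which $P'_\infty$ has no zero on $T_b$ is open. It has infinite area, since it contains a cone on which one monomial dominates. On each compact subset of it, $|P|>|F|^n$ for large $t$. ∎

## 7. The Non-collision Lemma

Fix a nowhere vanishing vector field $\xi$ on $\mathbb RU$, tangent on $R_1$ to a fibration by circles. Relative to $\xi$, an embedded circle has rotation number $\pm1$ if it is contractible, and $0$ otherwise. Push $\mathbb RU$ off itself along $i\xi$, to get a properly embedded oriented surface $R'$.

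For a compact oriented surface $H$ mapped to $U$, with boundary in $\mathbb RU$, set
$$I(H)=H\cdot R'.$$
This is the integral over $H$ of a closed form supported away from $\mathbb RU$. We use three facts about it.

First, $I$ vanishes on compact complex curves. By Lemma 2.1, such a curve deforms in $U$ to a multiple of $\Gamma_F$. Conjugation reverses the orientation of $\Gamma_F$ and preserves those of $U$ and $\mathbb RU$. So $\Gamma_F\cdot\mathbb RU=0$.

Second, suppose that $H$ is immersed and that its inward normal along $\partial H$ is $i$ times the tangent. Near the boundary, $H$ meets $R'$ where that tangent points along $\xi$. Hence $I(H)$ is, up to sign, the rotation number of $\partial H$ plus a signed count of the interior points of $H$ on $\mathbb RU$.

Third, write $\epsilon(k)\in\{0,1\}$ for the parity of $k$. On a smooth Harnack curve each hole has rotation number $1$, and the rim has rotation number $\epsilon(n)-1$. Therefore
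$$|I(\Gamma^+)|=n^2(g-1)+\epsilon(n).\tag{4}$$

**Lemma 7.1.** *Let $\Gamma\in\Lambda_k$ be an integral real curve whose normalization is divided by its real points, and let $H$ be a half. Then*
$$|I(H)|\le k^2(g-1)+2-\epsilon(k).$$

*Proof.* Let $\gamma$ be the geometric genus and $\gamma+\delta$ the arithmetic genus. Near each singular point, deform the parametrization generically and holomorphically, commuting with conjugation. Cut off the deformation where the curve is embedded. This gives an equivariant immersion with $\delta$ transverse double points, and it does not change $I(H)$.

Suppose that $\delta_1$ of the double points are crossings of real branches and $\delta_2$ are solitary. The interior of $H$ meets $\mathbb RU$ in $\delta_2$ points.

The boundary of $H$ has at most $\gamma+1$ components. Smooth its crossings according to the orientation. This gives at most $\gamma+1+\delta_1$ embedded circles, with the same total rotation number. If $k$ is odd, one of them is not contractible. Hence $|I(H)|\le\gamma+1+\delta-\epsilon(k)$. ∎

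**Lemma 7.2 (Non-collision Lemma).** *The set $\mathcal B$ is closed in $\Lambda_n(\mathbb R)$.*

*Proof.* Let $\Gamma_k\to\Gamma$ with $\Gamma_k\in\mathcal B$. By Lemma 4.2 we may take the $\Gamma_k$ smooth. They stay in a compact subset of $U$. We pass to subsequences freely.

*Step 1. Either $\Gamma$ is integral, or $g=n=2$ and $\Gamma$ is the union of two distinct real curves in $\Lambda_1$.*

On $U\setminus\mathbb RU$, the currents $[\Gamma_k^+]$ are closed and positive, and are bounded above by $[\Gamma_k]$. They converge to a non-negative combination of the irreducible components of $\Gamma\setminus\mathbb RU$.

Each such component is either a half of a dividing component of $\Gamma$, or a whole component of $\Gamma$ with its real points removed. Those of the second kind contribute nothing to $I$. If the halves $H_i$ and $\bar H_i$ occur with multiplicities $m_i^+$ and $m_i^-$, we get
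$$\lim I(\Gamma_k^+)=\sum_i(m_i^+-m_i^-)\,I(H_i).\tag{5}$$

We claim that $|m_i^+-m_i^-|\le1$. At a general point of $\partial H_i$, choose real coordinates $(x,y)$ in which the component is $y=0$. The two multiplicities are the degrees of the local projection $x:\Gamma_k^+\to\mathbb C$ over the upper and lower half-discs. Their difference is the signed number of points of $\partial\Gamma_k^+$ on a real segment $x=\text{const}$. The signs alternate along the segment, because $\partial\Gamma_k^+=\partial W_k$. This proves the claim.

List the components of $\Gamma$ with multiplicity, as members of $\Lambda_{n_1},\dots,\Lambda_{n_r}$. Then $\sum n_i=n$. Since $2-\epsilon(n_i)\le n_i$, equations (4) and (5) and Lemma 7.1 give
$$n^2(g-1)\le\sum_{i=1}^r\bigl(n_i^2(g-1)+n_i\bigr).$$
Equivalently,
$$(g-1)\sum_{i=1}^r n_i(n-n_i)\le n .$$
If $r\ge2$, this forces $g=n=2$ and equality. A repeated component contributes at most once to (5), so the two components are distinct and real.

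In either case $\Gamma$ is reduced.

*Step 2. No real branch passes through a singular point.*

Let $q$ be a real singular point of $\Gamma$. Choose a small ball $B$ around $q$, invariant under conjugation, with boundary transverse to $\Gamma$. Let $f_k\to f$ be real local equations. Define holomorphic forms $\omega_k$ on $\Gamma_k\cap B$ by $\Omega=df_k\wedge\omega_k$, and define $\omega$ on the smooth part of $\Gamma\cap B$ in the same way.

After a change of sign, $W_k\cap B$ is the real set $f_k\le0$. By Definition 4.1(1), $\omega_k$ is then *positive* along all of $\partial\Gamma_k^+\cap B$. It defines a positive measure $\lambda_k$ there. For $\phi$ holomorphic, Stokes' theorem gives
$$\int\phi\,d\lambda_k=-\int_{\Gamma_k^+\cap\partial B}\phi\,\omega_k.\tag{6}$$

The right side converges, because $\Gamma$ is smooth along $\partial B$. Taking $\phi=1$, we see that the masses of the $\lambda_k$ are bounded.

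On every branch of a singular plane curve germ, $\omega$ has a pole. Along a real branch, $|\omega|$ would therefore have infinite integral. This contradicts Fatou's lemma.

*Step 3. Every real singular point is a solitary node.*

By Step 2, the branches at $q$ come in conjugate pairs. The sets $\Gamma_k^+\cap\partial B$ converge to the boundaries of one branch from each pair. Write $f=f_+f_-$, where $f_+$ defines those branches.

The measures $\lambda_k$ concentrate at $q$. So (6) gives, for some constant $\kappa$,
$$\operatorname{Res}_q\begin{bmatrix}\phi\,\Omega\\ f_+,\ f_-\end{bmatrix}=\kappa\,\phi(q)$$
for every polynomial $\phi$ in the local coordinates.

By the local duality theorem [GrH, Chapter 5], this residue defines a nondegenerate pairing on $\mathcal O_q/(f_+,f_-)$. Since it vanishes on the maximal ideal, that algebra is $\mathbb C$. Thus $f_+=0$ and $f_-=0$ are smooth and transverse, and $q$ is a solitary node.

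Moreover $\kappa\ne0$, so $\Gamma_k$ has real points near $q$. By the Morse lemma they form exactly one oval.

*Step 4. The limit is a Harnack curve.*

The real locus of $\Gamma$ consists of smooth ovals and solitary nodes. Together they are in bijection with the $p+1$ ovals of $\Gamma_k$.

This excludes the exceptional case of Step 1. A component in $\Lambda_1$ would have a non-contractible oval, while for $n=2$ all ovals of $\Gamma_k$ are contractible. So $\Gamma$ is integral.

Suppose that $\Gamma$ has $s$ solitary nodes. Its normalization has $p+1-s$ ovals and genus at most $p-s$. By Harnack's bound the genus equals $p-s$, so there are no other singular points. Thus $\Gamma_k$ is obtained topologically from $\Gamma$ by opening its nodes, and $\Gamma\in\mathcal B$. ∎

## 8. Proof of the main theorem

We use the following description of the components of the real character varieties.

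- For $n\ge3$, the components for $PSL_n(\mathbb R)$ other than the Hitchin components are distinguished by the topological type of the flat bundle. Up to conjugation by $PGL_n(\mathbb R)$ there is one Hitchin component [H2].
- For $n=2$, the components are distinguished by the Euler class $e$ [Go2]. When $e\ne0$, the component is a vector bundle over $\mathrm{Sym}^{2g-2-|e|}\Sigma$. When $|e|=2g-2$, it is Teichmüller space [H1].

The next statement contains both theorems of the introduction.

**Main Theorem.** *Let $g\ge2$ and $n\ge1$.*

1. *We have $\mathcal M=\mathrm{Hit}_n$.*
2. *The holes can be numbered continuously over $\mathcal B$, and $J=(J_1,\dots,J_p):\mathcal B\to[0,\infty)^p$ is a homeomorphism.*
3. *The functions $J_i$ generate a Hamiltonian action of $\mathbb R^p/\mathbb Z^p$ on $\mathrm{Hit}_n$. There is an equivariant symplectomorphism $\mathrm{Hit}_n\to\mathbb C^p$ that carries $J$ to the standard moment map.*

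*Proof.* The set $\mathcal H$ is non-empty by Proposition 5.1 and Lemma 4.3(1). It is open by Lemma 4.3(4). It is closed by Lemmas 7.2 and 4.3(2).

So $\mathcal M$ is a union of components of the character variety. All its points are absolutely irreducible, and hence it is a symplectic manifold of dimension $2p$. By Lemma 4.3(3), its components correspond to those of $\mathcal B$. We prove (2) and (3) on each component, and then show that the only component is $\mathrm{Hit}_n$.

*The areas.* Let $\mathcal B'\to\mathcal B$ be the finite cover given by numberings of the holes. The map $J:\mathcal B'\to[0,\infty)^p$ is a local homeomorphism by Lemma 4.2. It is proper by Lemmas 6.1 and 7.2. It is therefore a homeomorphism on each component.

A deck transformation that preserves a component fixes its only point with $J=0$, and so is trivial. This proves (2) on each component of $\mathcal B$.

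*The torus action.* Let $\mathcal M_0$ be a component of $\mathcal M$. The $J_i$ are analytic functions on it. They commute by Proposition 3.1. Their flows are complete, because the fibers of $J$ are compact.

Over a smooth curve, Proposition 3.1 and Lemma 4.2 show that the flow of $J_i$ translates the line bundle with velocity $\pm[O_i]\in H_1(\Gamma;\mathbb Z)$. The $O_i$ are a basis of the conjugation-invariant part of this lattice. So the flows give a free and transitive action of $\mathbb R^p/\mathbb Z^p$ on the fiber.

These fibers are dense, by analyticity. Hence the action extends to $\mathcal M_0$. It is effective, and its moment map is proper with image $[0,\infty)^p$.

A connected symplectic toric manifold with proper moment map is determined, up to equivariant symplectomorphism, by the image of that map [KL, Proposition 6.5]. Therefore $\mathcal M_0\cong\mathbb C^p$.

*The component.* Conjugation by $a$ preserves each fiber of $\mathcal M\to\mathcal B$, and hence preserves $\mathcal M_0$. So the sign of $\det\rho$ is a $T$-invariant character of $\pi$. Since $N$ is odd,
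$$H^1(\pi;\mathbb Z/2)^T=H^1(T;\mathbb Z/2)=0.\tag{7}$$
Thus each $\rho\in\mathcal M_0$ is a positive character times a representation in $SL_n(\mathbb R)$. This settles the case $n=1$.

Let $n\ge3$, and suppose that the projectivization of $\rho$ is not Hitchin. For sign characters $\varepsilon_1,\varepsilon_2$, the representation
$$\varepsilon_1\oplus\varepsilon_2\oplus\varepsilon_1\varepsilon_2\oplus1^{\oplus(n-3)}$$
has second Stiefel–Whitney class $\varepsilon_1\cup\varepsilon_2$, which can take either value. So the projectivization of $\rho$ deforms to that of such a sum. Lifting the deformation gives a reducible point of $\mathcal M_0$, which is impossible.

For $n=2$, the same argument with the trivial representation excludes $e=0$. When $e\ne0$, the space $\mathcal M_0$ is the product of $\mathbb R^{2g}$ with a finite cover of the corresponding component for $PSL_2(\mathbb R)$. Since $\mathcal M_0$ is simply connected, $\mathrm{Sym}^{2g-2-|e|}\Sigma$ has finite fundamental group. Hence $|e|=2g-2$.

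In all cases $\mathcal M_0=\varepsilon\otimes\mathrm{Hit}_n$ for a sign character $\varepsilon$. These twists are distinct components. Indeed, each matrix of a Hitchin representation has real eigenvalues of one sign [L], so its trace never vanishes.

The component $\mathrm{Hit}_n$ is invariant under conjugation by $a$, because $j$ is a representation of $T$. Hence $\varepsilon$ is $T$-invariant, and it is trivial by (7). So $\mathcal M_0=\mathrm{Hit}_n$, which completes the proof. ∎

**Corollary 8.1.** *No essential simple closed curve on $\Sigma$ commutes with all the $z_{ik}$.*

*Proof.* The Hamiltonian flow of the trace of such a curve would preserve the compact fibers of $\mathrm{Hit}_2\to\mathcal B$. By [Go1], this flow projects to a Fenchel–Nielsen twist of nonzero speed. The orbits of a twist are unbounded. ∎

## References

[AK] A. Altman and S. Kleiman, *Compactifying the Picard scheme*, Adv. Math. 35 (1980).

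[B] A. Beauville, *Determinantal hypersurfaces*, Michigan Math. J. 48 (2000).

[BCT] C. Boutillier, D. Cimasoni and B. de Tilière, *Minimal bipartite dimers and higher genus Harnack curves*, arXiv:2112.12622.

[Ca] F. Camacho-Cadena, *Self-intersecting curves on a pair of pants and periodic orbits of Hamiltonian flows*, arXiv:2507.19191.

[CG] M. Chas and S. Gadgil, *The Goldman bracket determines intersection numbers for surfaces and orbifolds*, arXiv:1209.0634.

[Go1] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

[Go2] W. Goldman, *Topological components of spaces of representations*, Invent. Math. 93 (1988).

[GKe] A. Goncharov and R. Kenyon, *Dimers and cluster integrable systems*, Ann. Sci. Éc. Norm. Supér. 46 (2013).

[GKo] A. Goncharov and M. Kontsevich, *Spectral description of non-commutative local systems on surfaces and non-commutative cluster varieties*, arXiv:2108.04168.

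[GrH] P. Griffiths and J. Harris, *Principles of Algebraic Geometry*, Wiley, 1978.

[GH] B. Gross and J. Harris, *Real algebraic curves*, Ann. Sci. Éc. Norm. Supér. 14 (1981).

[H1] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

[H2] N. Hitchin, *Lie groups and Teichmüller space*, Topology 31 (1992).

[KL] Y. Karshon and E. Lerman, *Non-compact symplectic toric manifolds*, SIGMA 11 (2015), 055.

[KO] R. Kenyon and A. Okounkov, *Planar dimers and Harnack curves*, Duke Math. J. 131 (2006).

[L] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

[M1] G. Mikhalkin, *Real algebraic curves, the moment map and amoebas*, Ann. of Math. 151 (2000).

[M2] G. Mikhalkin, *Quantum indices and refined enumeration of real plane curves*, Acta Math. 219 (2017).

[MR] G. Mikhalkin and H. Rullgård, *Amoebas of maximal area*, Int. Math. Res. Not. (2001).

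[R] V. Rokhlin, *Complex topological characteristics of real algebraic curves*, Russian Math. Surveys 33 (1978).

[St] P. Stebe, *Conjugacy separability of certain Fuchsian groups*, Trans. Amer. Math. Soc. 163 (1972).

[SWZ] Z. Sun, A. Wienhard and T. Zhang, *Flows on the PGL(V)-Hitchin component*, Geom. Funct. Anal. 30 (2020).

[SZ] Z. Sun and T. Zhang, *The Goldman symplectic form on the PGL(V)-Hitchin component*, arXiv:1709.03589.

[W] A. Wakuda, *Separability criteria for loops via the Goldman bracket*, arXiv:2511.18503.
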